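\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Singular Leray--Hopf solutions to the quasi-geostrophic equation]{Everywhere singular Leray--Hopf solutions to the 2D dissipative quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decay and regularity of weak solutions to the unforced 2D quasi-geostrophic equation on the torus, with dissipation $(-\Delta)^\alpha$. For all small $\alpha>0$ we construct Leray--Hopf solutions that are unbounded in every open set, at every time of an arbitrarily long interval. Up to a large constant factor, their energy can follow any $C^1$ law of decay strictly faster than the one imposed by Poincar\'e's inequality. We also show that solutions in the energy class need not decay at all if the energy inequality is not required. The proofs rest on a convex integration scheme that produces temperatures with positive Sobolev regularity, although the nonlinearity is weakly continuous in $L^2$.
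\end{abstract}

\maketitle

\section{Introduction and statement of results}

This article concerns the quasi-geostrophic equation
\begin{equation}\label{eq:qg}
\theta_t+u\cdot\nabla\theta+\nu\Lambda^{2\alpha}\theta=0,\qquad u=u[\theta]=-\nabla^\perp\Lambda^{-1}\theta,
\end{equation}
on $\T^2=\R^2/2\pi\Z^2$. Here $\Lambda=(-\Delta)^{1/2}$, $\nabla^\perp=(-\partial_2,\partial_1)$, and the temperature $\theta$ is real and has zero mean. Our main interest is in $\nu=1$. Following current usage, we call $\alpha=\frac12$ \emph{critical} and $\alpha<\frac12$ \emph{supercritical}.

A \emph{weak solution} is a weakly continuous curve in $L^2$ that satisfies \eqref{eq:qg} in the sense of distributions, with $u\cdot\nabla\theta=\operatorname{div}(u\theta)$. It is in the \emph{energy class} if it belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;H^\alpha)$ for all $T$. It is a \emph{Leray--Hopf solution} if, in addition,
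\begin{equation}\label{eq:energy}
\|\theta(t_2)\|_{L^2}^2+2\nu\int_{t_1}^{t_2}\|\Lambda^\alpha\theta\|_{L^2}^2\,dt\le\|\theta(t_1)\|_{L^2}^2
\end{equation}
for $t_1=0$, for almost every $t_1>0$, and for all $t_2>t_1$. We begin with what is known about these solutions.

Resnick \cite{Re} constructed a global Leray--Hopf solution for every datum in $L^2$. Decay was studied by Constantin and Wu \cite{CW1} and by C\'ordoba and C\'ordoba \cite{CC}. In the whole plane and for $\frac12<\alpha\le1$, Niche and Schonbek \cite{NS} proved that the $L^2$ norm tends to zero with no uniform rate, and they found rates for the $L^q$ norms under further integrability assumptions. Such estimates are derived for smooth approximations and then carried over to the limit.

In the critical case smooth solutions are global (Kiselev, Nazarov and Volberg \cite{KNV}), and Leray--Hopf solutions are smooth for $t>0$ (Caffarelli and Vasseur \cite{CV}). In the supercritical case, Constantin and Wu showed that solutions in $C^\beta$, $\beta>1-2\alpha$, are smooth \cite{CW2}, and that the energy inequalities for the truncations $(\theta-c)_\pm$ imply boundedness for $t>0$ \cite{CW3}. Eventual regularity is due to Silvestre \cite{Si}, Dabkowski \cite{Da} and Kiselev \cite{Ki}. Colombo and Haffter \cite{CH1,CH2} proved partial regularity of suitable solutions for $\alpha$ near $\frac12$. Whether supercritical Leray--Hopf solutions are regular has remained open; see the survey by Esteban \cite{Es}.

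In the opposite direction, Buckmaster, Shkoller and Vicol \cite{BSV} used convex integration to construct anomalous solutions for which $\theta$ is a distribution. Steady ones were found by Cheng, Kwon and Li \cite{CKL}. Dai, Giri and Radu \cite{DGR} and Isett and Looi \cite{IL} reached every negative H\"older exponent, and Bru\`e, Jin and Nguyen \cite{BJN} reached $L^p$ for $p$ slightly larger than $\frac43$. None of these works gives $\theta\in L^2$, where the nonlinearity becomes weakly continuous \cite{Re,IV}. The non-unique Leray--Hopf solutions of Mengual and Solera \cite{MS} are driven by a force and are smooth for $t>0$.

Our main result, Theorem \ref{th:leray}, answers the regularity question in the negative for small $\alpha$. Throughout the article
\[
s=10^{-11}.
\]
The first theorem shows that membership in the energy class does not imply decay.

\begin{Theorem}\label{th:connect}
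Let $0<\alpha\le\frac12$, $0\le\nu\le1$ and $T>0$. Given two real trigonometric polynomials $\theta^0,\theta^1$ with zero mean, there is a weak solution $\theta\in C([0,T];H^s)$ to \eqref{eq:qg} with $\theta(0)=\theta^0$ and $\theta(T)=\theta^1$. In particular, for $\alpha\le s$ the energy class contains a nonzero time-periodic solution with $\theta(0)=0$.
\end{Theorem}

The proof is an iteration of the kind introduced by De Lellis and Sz\'ekelyhidi \cite{DS}. A wave of amplitude $G$ and frequency $k$ exerts a mean stress of size only $G^2/k$. Hence, if the frequency grows by a factor $K$ at each step, convergence in $L^2$ requires the stress to shrink by more than $K$. We achieve this by combining three observations. First, for a single modulated plane wave, the oscillating part of the self-interaction has relative size about $K^{-2}$. Second, a wave can be switched on abruptly, one small square at a time, so that the error made in creating it is concentrated in space and time. Third, the remaining errors are much smaller, and can be corrected by a second kind of wave which is very cheap to create.

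Several ingredients come from earlier work. Separating directions in time by a Newton iteration is due to Giri and Radu \cite{GR}, and was used for \eqref{eq:qg} in \cite{DGR,IL}. Concentration in space comes from Buckmaster and Vicol \cite{BV}, concentration in time from Cheskidov and Luo \cite{CL}, and the use of one localized block at a time is reminiscent of Bru\`e, Colombo and Kumar \cite{BCK}. Our expansions of multipliers on waves are of the type found in \cite{IV,BSV}.

The next theorem says that the $L^2$ norm can be prescribed at all times.

\begin{Theorem}\label{th:profile}
Let $0<\alpha\le\frac12$, $0\le\nu\le1$, $\eta>0$, and let $e$ be a positive Lipschitz function on $[0,T]$. For every sufficiently large $A$ there is a weak solution $\theta\in C([0,T];H^s)$ to \eqref{eq:qg} such that, for all $t\in[0,T]$,
\[
\|\theta(t)\|_{L^2}^2=A^2e(t),\qquad \|\Lambda^s\theta(t)\|_{L^2}\le(1+\eta)\|\theta(t)\|_{L^2},
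\]
and $\theta(t)\notin L^3(U)$ for every nonempty open set $U\subset\T^2$.
\end{Theorem}

To prove it we add at each step a cloud of small radial vortices. They store energy but exert no mean force. We can now state the main result.

\begin{Theorem}\label{th:leray}
Let $\nu=1$, $0<\alpha\le s$ and $T>0$. Let $e\in C^1([0,T])$ be positive, with $e'<-2e$. For every sufficiently large $A$ there is a global Leray--Hopf solution to \eqref{eq:qg} with the following properties.
\begin{enumerate}
\item $\theta\in C([0,T];H^s)$ and $\|\theta(t)\|_{L^2}^2=A^2e(t)$ for $0\le t\le T$.
\item Inequality \eqref{eq:energy} holds, and is strict, for all $0\le t_1<t_2\le T$.
\item For every $t\in[0,T]$ and every nonempty open set $U$, $\theta(t)\notin L^3(U)$.
\end{enumerate}
In particular, every point of $\T^2\times[0,T]$ is singular.
\end{Theorem}

By \eqref{eq:energy} and Poincar\'e's inequality, the condition $e'\le-2e$ is necessary. The passage from a prescribed energy to the energy inequality follows an idea of Colombo, De Lellis and De Rosa \cite{CDD} for the hypodissipative Navier--Stokes equations.

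\begin{Remark}
Theorem \ref{th:leray} shows that the $L^\infty$ bound of \cite{CW3}, the $L^q$ decay estimates for $q\geq 3$, and partial regularity cannot be deduced from the equation and \eqref{eq:energy} alone. Our solutions have rough data and are not limits of the usual viscous approximations. We make no claim about blow-up from smooth data.
\end{Remark}

\begin{Remark}
We have not tried to optimize $s$. Some restriction on $\alpha$ is needed in Theorem \ref{th:leray}, since for $\alpha=\frac12$ all solutions in the energy class satisfy the energy equality \cite[Remark 2.2]{Yu}. The range $s<\alpha<\frac12$ and the case of the whole plane are left open. For $\nu=0$, Theorem \ref{th:connect} gives solutions in $C([0,T];H^s)$ that conserve neither the $L^2$ norm nor the Hamiltonian $\|\Lambda^{-1/2}\theta\|_{L^2}^2$.
\end{Remark}

Section \ref{sec:prelim} contains the notation and two basic estimates. In Section \ref{sec:iteration} we carry out the iteration and prove Theorem \ref{th:connect}. Theorems \ref{th:profile} and \ref{th:leray} are proved in Section \ref{sec:energy}.

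\section{Preliminaries}\label{sec:prelim}

From now on $0<\alpha\le\frac12$. All estimates are uniform in $\nu\in[0,1]$. We write
\[
\cE(\theta)=\theta_t+u[\theta]\cdot\nabla\theta+\nu\Lambda^{2\alpha}\theta .
\]
The \emph{spectrum} of a function is the support of its Fourier coefficients in $x$. Homogeneous multipliers act as zero on constants.

\subsection{The nonlinear term}
For a symmetric matrix field $S$ let $\cD S=\nabla^\perp\cdot\operatorname{div}S$. Then $\cD(f\,\mathrm{Id})=0$ for every scalar $f$. On functions with zero mean, $\cD$ has a right inverse $\cD^{-1}$ with symbol $-(\zeta\otimes\zeta^\perp+\zeta^\perp\otimes\zeta)/|\zeta|^4$, which is bounded from $L^2$ to $L^\infty$. With $P_\tau=e^{-\tau\Lambda}$, define
\[
\cT(\theta,\theta')=\int_0^\infty\operatorname{sym}\big(P_\tau u[\theta]\otimes P_\tau u[\theta']\big)\,d\tau .
\]
For smooth $\theta$ we have
\begin{equation}\label{eq:stress}
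u[\theta]\cdot\nabla\theta=\cD\cT(\theta,\theta).
\end{equation}
This is Rellich's identity for the harmonic function $\Psi(x,\tau)=P_\tau\psi$, where $\psi=-\Lambda^{-1}\theta$. Indeed,
\[
\operatorname{div}(\nabla\Psi\otimes\nabla\Psi)+\partial_\tau(\Psi_\tau\nabla\Psi)=\tfrac12\nabla(|\nabla\Psi|^2+\Psi_\tau^2).
\]
We integrate in $\tau$, use $\Psi_\tau|_{\tau=0}=\theta$ and apply $\nabla^\perp\cdot$. This gives $\cD\int\nabla\Psi\otimes\nabla\Psi\,d\tau=-u\cdot\nabla\theta$, and \eqref{eq:stress} follows because $\nabla^\perp\Psi\otimes\nabla^\perp\Psi=|\nabla\Psi|^2\mathrm{Id}-\nabla\Psi\otimes\nabla\Psi$. See Isett and Ma \cite{IM} for related divergence forms.

\subsection{Parameters and notation}
Fix $N=2000$, $\delta=10^{-6}$ and $p=4+1/N$. Each step of the iteration depends on one large number $X$, through
\[
B=X^\delta,\quad K=B^N,\quad a=X^{N-19},\quad d=X^{18-N},\quad E=X^{-2}K^2B^{-27},
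\]
and the weight $W(x)=(1+|x|/d)^{-p}$, where $|x|$ is the distance to $0$ in $\T^2$. Here $a$ is an amplitude, $d$ a length and $E$ an energy. The next step uses $X_+=XB$, and a subscript $+$ marks the corresponding quantities. Thus
\begin{equation}\label{eq:param}
ad=X^{-1},\quad a_+=aKB^{-19},\quad d_+=dB^{18}/K,\quad EB^{-2}\le E_+\le EB^{-1}.
\end{equation}

We write $F\lesssim F'$ if $F\le C(\log X)^CF'$, where $C$ depends only on $\alpha$ and on the orders of the derivatives and expansions involved. For large $X$, a spare positive power of $B$ absorbs such a factor. We write $F\approx F'$ for equivalence up to constants. The notation $f=O_\lambda(F)$ means that $|\nabla^jf|\lesssim\lambda^jF$ pointwise for every $j\ge0$, derivatives being taken in $x$.

A remainder is \emph{negligible} if it can be made uniformly smaller than any prescribed power of $1/X$ by carrying our expansions to a high enough order. All amplitudes, frequencies and time scales below lie between fixed powers of $X$. Therefore a remainder that gains arbitrarily many powers of $1/B$ is negligible, and the order of the expansions can be fixed once and for all.

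\subsection{Estimates}
An \emph{envelope} is a finite sum of positive multiples of translates of $W$. Every envelope $I$ satisfies
\begin{equation}\label{eq:slow}
I(x-y)\le(1+|y|/d)^pI(x).
\end{equation}
The first lemma shows that envelopes survive the nonlocal terms in \eqref{eq:qg}.

\begin{Lemma}\label{lm:weight}
Let $\lambda\ge X^N$, let $I$ be an envelope, $Z=O_\lambda(I)$ and $z=\cD Z$. Then
\[
u[z]=O_\lambda(\lambda^2\sup I),\qquad \Lambda^{2\alpha}Z=O_\lambda(a\lambda I).
\]
If $u[\theta]=O_\lambda(a)$ and $\|\nabla^j\theta\|_{L^2}\lesssim\lambda^j$ for all $j\geq0$, then $\cT(\theta,z)=O_\lambda(a\lambda I)$.
\end{Lemma}

\begin{proof}
By Leibniz's rule it is enough to bound the functions themselves. We regard them as periodic functions on $\R^2$. We claim that
\begin{equation}\label{eq:conv}
\Gamma*I\lesssim a\lambda I\quad\text{if}\quad\|\Gamma\|_{L^1(\R^2)}\lesssim a\lambda\ \text{ and }\ 0\le\Gamma(y)\lesssim|y|^{-4}+|y|^{-2-2\alpha}.
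\end{equation}
It suffices to take $I=W$. Let $\rho=(|x|+d)/2$. For $|y|\le\rho$ we have $W(x-y)\lesssim W(x)$, and we use the $L^1$ bound. Summing over period cells, we see that $|y|>\rho$ contributes
\[
\lesssim\rho^{-4}\|W\|_{L^1(\T^2)}\lesssim d^2\rho^{-4}\lesssim d^{2-p}W(x).
\]
Since $d^{2-p}\le X^{2N-35}\le a\lambda$, this proves \eqref{eq:conv}.

The function $P_\tau u[z]$ is the convolution of $Z$ with third derivatives of a multiple of $(|y|^2+\tau^2)^{-1/2}$. When $\tau\le1/\lambda$, we split this function with a smooth cutoff at $|y|\approx1/\lambda$, and in the inner part we move the three derivatives to $Z$. Using \eqref{eq:slow} and $1/\lambda\le d$, we get for all $\tau\ge0$
\[
|P_\tau u[z](x)|\lesssim\int_{\R^2}(|y|+\tau+1/\lambda)^{-4}I(x-y)\,dy .
\]
The case $\tau=0$ is the bound for $u[z]$. Positivity of the Poisson kernel and the Cauchy--Schwarz inequality give $|P_\tau u[\theta]|\lesssim\min(a,1/\tau)$. Integrating in $\tau$, we find $|\cT(\theta,z)|\lesssim\Gamma*I$ with
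\[
\Gamma(y)=\min\big\{a(|y|+1/\lambda)^{-3},\ |y|^{-4}\log(2+a|y|)\big\},
\]
to which \eqref{eq:conv} applies. Finally, we write $\Lambda^{2\alpha}Z$ as an integral of second differences. It is bounded by $\lambda^{2\alpha}I+\Gamma*I$ with $\Gamma=|y|^{-2-2\alpha}1_{|y|>1/\lambda}$, and \eqref{eq:conv} applies again.
\end{proof}

The second lemma describes modulated plane waves. The factor $\sigma^2$ in part (c) is essential.

\begin{Lemma}\label{lm:wave}
Let $\xi\in\Z^2$ and $1\le\lambda\le\sigma\le|\xi|/B$. Let $g=O_\sigma(G)$, where $G$ is a constant. The following hold up to negligible terms, with $\tilde g,S,F,f$ supported in $\operatorname{supp}g$.
\begin{enumerate}
\item[(a)] If $m$ is smooth away from $0$ and homogeneous of degree $r$, then $m(D)(ge^{i\xi\cdot x})=\tilde ge^{i\xi\cdot x}$ with $\tilde g=O_\sigma(|\xi|^rG)$.
\item[(b)] $ge^{i\xi\cdot x}=\cD S$ with $|S|\lesssim G/|\xi|^2$.
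\item[(c)] Suppose $g=e^{i\Phi}b$, with $b=O_\lambda(G)$ and $\Phi=O_\lambda(\sigma/\lambda)$ real. Let $w=\re(ge^{i\xi\cdot x})$ and $\omega=\xi^\perp/|\xi|$. Then
\[
u[w]\cdot\nabla w=\cD\Big(\frac{b^2}{4|\xi|}\,\omega\otimes\omega+F\Big)+\re(fe^{2i\xi\cdot x}),
\]
where $F=O_\lambda(\sigma G^2/|\xi|^2)$ is real and symmetric, and $f=O_\sigma(\sigma^2G^2/|\xi|)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The part of $g$ with frequencies above $|\xi|/10$ is negligible, together with its derivatives. So we may expand each symbol in a Taylor polynomial about the carrier frequencies. Every order gains a factor $\sigma/|\xi|\le1/B$, and the polynomial acts as a differential operator. This proves (a).

For (b), let $S$ be $ge^{i\xi\cdot x}$ times the symbol of $\cD^{-1}$ at $\xi$. Then $ge^{i\xi\cdot x}-\cD S=g_1e^{i\xi\cdot x}$ with $g_1=O_\sigma(G\sigma/|\xi|)$, and we iterate.

For (c), put $w_1=ge^{i\xi\cdot x}$. By \eqref{eq:stress},
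\[
u[w]\cdot\nabla w=\tfrac12\cD\cT(w_1,\overline{w_1})+\tfrac12\re\big(u[w_1]\cdot\nabla w_1\big).
\]
The symbol of $\cT$ is
\[
-\frac{\operatorname{sym}(\zeta_1^\perp\otimes\zeta_2^\perp)}{|\zeta_1||\zeta_2|(|\zeta_1|+|\zeta_2|)},
\]
which equals $\omega\otimes\omega/(2|\xi|)$ at $(\xi,-\xi)$. This gives the main term. The other terms of the expansion are bounded multiples of $|\xi|^{-1-|\beta|-|\beta'|}\partial^\beta g\,\overline{\partial^{\beta'}g}$ with $|\beta|+|\beta'|\ge1$. Since $\partial^\beta g=e^{i\Phi}O_\lambda(\sigma^{|\beta|}G)$, the phases cancel, and the bound for $F$ follows.

The symmetrized symbol of $u[w_1]\cdot\nabla w_1$ is $\frac12(\zeta_1^\perp\cdot\zeta_2)(|\zeta_1|^{-1}-|\zeta_2|^{-1})$. It is homogeneous of degree one, and both factors vanish at $(\xi,\xi)$. Its expansion therefore starts at order two, which gives the bound for $f$.
\end{proof}

\section{Weak solutions that do not decay}\label{sec:iteration}

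\subsection{Admissible pairs}
We work with solutions to
\begin{equation}\label{eq:relaxed}
\cE(\theta)+\cD R=0\quad\text{on }\T^2\times[0,T].
\end{equation}
Here $\theta$ is a trigonometric polynomial with zero mean and Lipschitz dependence on $t$, and the stress $R$ is a bounded measurable symmetric matrix field.

Such a pair is \emph{$X$-admissible} if $|\theta|+|u[\theta]|\le a$, and if $[0,T]$ is divided into finitely many intervals, called \emph{blocks}, with the following properties. Each block $J$ has a frequency $\lambda\in[X^N,X^{13N/\delta}]$, and the frequencies of adjacent blocks differ by a factor of at most $2$. On $J$ we have $R=R_1+R_2$, and:
\begin{enumerate}
\item[(A1)] The spectrum of $\theta$ lies in $\{|\zeta|\le\lambda\}$, and $1\le Ba\lambda|J|\le2$.
\item[(A2)] $R_1=0$ on the second half of $J$. The first half is divided into intervals $J'$, called \emph{windows}, with $1\le KB^{-41}a\lambda|J'|\le2$. For each window there are points $y_1,y_2,y_3$ such that
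\[
|R_1|\le\frac{a}{\lambda^2|J'|}\sum_{i=1}^3W(x-y_i)\quad\text{on }J'.
\]
\item[(A3)] $|R_2|\le a^2\lambda^{-1}V$, where $V=\sum_i\varepsilon_iW(x-x_i)$ is a nonzero envelope with
\[
\varepsilon_i\ge K^{-3},\qquad V\le K^{-3/2},\qquad\sum_i\varepsilon_i^{1/2}\le KB^5 .
\]
\end{enumerate}
The large, localized stress $R_1$ comes from switching waves on and off, and $R_2$ collects all other errors. Note that $\sum\varepsilon_i\le K^{-3/4}KB^5\le K^{1/2}$, and hence
\begin{equation}\label{eq:RL1}
\|R(t)\|_{L^1}\lesssim KX^{-2}\lambda^{-1}.
\end{equation}

\begin{Proposition}\label{pr:step}
Let $X$ be large and let $(\theta,R)$ be $X$-admissible, with $\sup_t\|\theta\|_{L^2}\le2$. Then there is an $X_+$-admissible pair $(\theta_+,R_+)$ such that $\sup_t\|\theta_+-\theta\|_{L^2}\le E^{1/2}$, and $\theta_+=\theta$ at $t=0$ and $t=T$.
\end{Proposition}

\subsection{Proof of Proposition \ref{pr:step}}
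We first outline the argument. We draw up a timetable in which at most one wave is present at any time. We then add correctors to $\theta$, which rearrange the stress in time until it coincides with the mean stress of these waves. Finally we add the waves and estimate what is left.

On a block of frequency $\lambda$, the spectrum of $\cE(\theta)$ lies in $\{|\zeta|\le2\lambda\}$. We may therefore apply to $R_1$ and $R_2$ a smooth Fourier cutoff at scale $\lambda$, equal to $1$ on this set, without affecting \eqref{eq:relaxed}. By \eqref{eq:slow}, the bounds in (A2) and (A3) then hold in the sense of $O_\lambda$.

\subsubsection{The tasks}
A \emph{task} consists of an interval $J$, an envelope $I$, and a stress $S_0=O_\lambda(I/|J|)$ on $J$ which is to be removed. Its waves will be placed in a \emph{working interval} contained in $J$.

Each window gives a task of \emph{type 1}, with $S_0=R_1$ and $I=a\lambda^{-2}\sum_iW(x-y_i)$. Both $J$ and the working interval are that window. Each block $J$ gives a task of \emph{type 2}, with $S_0=R_2$ and $I=|J|a^2\lambda^{-1}V$. Its working interval is the second half of $J$. The working intervals form a partition of $[0,T]$.

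Put $\gamma=a\lambda|J|$. Since $W\ge X^{-4N}$, we have
\begin{equation}\label{eq:task}
\begin{aligned}
&\gamma\approx B^{41}/K,&&X^{-5N}\le\lambda^2I/a\le3&&\text{for type 1},\\
&\gamma\approx 1/B,&&X^{-5N}\le\lambda^2I/a\le K^{-3/2}&&\text{for type 2}.
\end{aligned}
\end{equation}
Let $r_0$ be the least integer with $\gamma^{r_0}\le X^{-20N}$. It is bounded independently of $X$. The task will be carried out in rounds $r=0,\dots,r_0-1$.

\subsubsection{The timetable}
Tile $\T^2$ by equal squares $Q$ with centers $x_Q$ and side in $[d_+/2,d_+]$, with an even number of squares in each row. Take a smooth partition of unity $\sum_Q\chi_Q^2=1$, where $\chi_Q=O_{1/d_+}(1)$ is supported in the concentric square $\frac32Q$. Note that $1/d_+\le\lambda$. The squares fall into four parity classes, and within a class the $\chi_Q$ have disjoint supports. Let $\Omega$ be the set of the four unit vectors $(1,0)$, $(0,1)$, $(1,\pm1)/\sqrt2$.

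Fix a task of type $j$. For each round $r$ and square $Q$ there is a unique $\lambda_*\in\{\lambda,2\lambda,4\lambda,\dots\}$ such that
\begin{equation}\label{eq:lstar}
\tfrac34\,a\lambda_*^{-2}<\gamma^rI(x_Q)\le3a\lambda_*^{-2}.
\end{equation}
For each $r$ and each $\omega\in\Omega$, sort the squares by parity and by the value of $\lambda_*$. Split each class into as few groups as possible of at most $n_j$ squares. Each group, with its $r$ and $\omega$, is a \emph{job}. A job has a wave frequency $k$, an amplitude $G$, a duration $L$ and a new block frequency $\mu$, given by
\[
\begin{array}{c|ccccc}
j&n_j&k&G&\mu&L\\ \hline
1&K^2B^{-36}&K\lambda_*&aKB^{-20}&k&B^{40}/(a\mu)\\
2&K^2B^{364}&KB^{-50}\lambda_*&aKB^{-220}&B^{100}k&B^{440}/(a\mu)
\end{array}
\]
For both types,
\begin{equation}\label{eq:ident}
\frac{G^2L}{k}=\frac a{\lambda_*^2},\qquad\frac G{k^2}=\frac{a_+}{B\mu^2},\qquad G^2n_jd_+^2=X^{-2}K^2B^{-40}.
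\end{equation}
By \eqref{eq:task} and the choice of $r_0$,
\begin{equation}\label{eq:mu}
K\lambda\le\mu\le X^{13N}\lambda .
\end{equation}

We check that the jobs fit in the working interval. Because $p>4$,
\[
\sum_QW(x_Q-y)^{1/2}\lesssim(d/d_+)^2=n_1\quad\text{for all }y.
\]
The duration $L$ is proportional to $1/\lambda_*$, and $\lambda/\lambda_*\lesssim(\lambda^2I(x_Q)/a)^{1/2}$. Each class has at most one incomplete group, and the durations of these groups form geometric series. So for type 1 the total duration is
\[
\lesssim\frac{B^{40}}{Ka\lambda}\lesssim\frac{|J|}B .
\]
For type 2 we have $\lambda^2I/a\le V$, and the total duration is
\[
\lesssim\frac{B^{390}}{Ka\lambda}\Big(\frac{n_1}{n_2}\sum_i\varepsilon_i^{1/2}+K^{-3/4}\Big)\lesssim\frac{B^{-5}}{a\lambda}\lesssim\frac{|J|}{B^4}.
\]

We give each job a time interval of length $L$, called its \emph{slot}, with frequency $\mu$. To make the frequencies vary slowly we add empty slots. For each $\mu=2^iK\lambda$, $i\ge0$, not exceeding the largest frequency of a job, take two empty slots of frequency $\mu$ and length $B^{40}/(a\mu)$. Their total length is at most $4B^{40}/(Ka\lambda)$. Starting at the left end of the working interval, lay down the jobs and one copy of the empty slots in increasing order of $\mu$. Then lay down the other copy in decreasing order. More than half of the working interval remains, and it forms a last empty slot of frequency $K\lambda$.

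In this way $[0,T]$ is divided into slots, and adjacent slots have frequencies within a factor $2$. We divide each slot into \emph{new blocks} of frequency $\mu$, and their first halves into \emph{new windows}, with the lengths required by (A1) and (A2) for $X_+$. By \eqref{eq:mu}, $X_+^N\le\mu\le X_+^{13N/\delta}$. A new block has length at most $2B^{18}/(Ka\mu)$, and a new window has length at most $2B^{60}/(K^2a\mu)$. Hence
\begin{equation}\label{eq:count}
\text{each third of a slot contains at least $K^2B^{-20}/20$ new windows.}
\end{equation}
For a job of type 2 the number is at least $K^2B^{380}/20$. In both cases it exceeds $n_j$.

To each square $Q$ of a job we can therefore assign a piecewise linear function $h_Q(t)$ as follows. It rises from $0$ to $1$ during one new window in the first third of the slot, returns to $0$ during one new window in the last third, and is constant otherwise. Different squares use different windows. Then $H_Q=\int h_Q^2\,dt\approx L$.

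\subsubsection{The correctors}
On each block we carry out the task of type 2 first, and then those of type 1. The stresses that do not belong to the current task are left unchanged.

Fix a task, and let $\vartheta_0$ be $\theta$ plus the correctors already added. Suppose that at round $r$ we have a temperature $\vartheta_r$ and a stress $S_r=O_\lambda(\gamma^rI/|J|)$ to be removed. Write
\[
\int_JS_r\,dt=\sum_{\omega\in\Omega}c_\omega\,\omega\otimes\omega,\qquad c_\omega=O_\lambda(\gamma^rI),
\]
and let $\beta_Q=\gamma^rI(x_Q)+\max_\omega\sup_{\frac32Q}|c_\omega|$. For a job of round $r$ and direction $\omega$, choose $\xi\in\Z^2$ orthogonal to $\omega$ with $k/4\le|\xi|\le k/2$. Set
\[
b=\sum_Qh_Q(t)b_Q(x),\qquad b_Q=\Big(\frac{4|\xi|}{H_Q}\Big)^{1/2}\chi_Q\,(\beta_Q+c_\omega)^{1/2},
\]
where the sum runs over the squares of the job. By \eqref{eq:lstar} and \eqref{eq:ident}, $b_Q=O_\lambda(G)$.

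Let $M_r$ be the sum of $b^2\,\omega\otimes\omega/(4|\xi|)$ over the jobs of round $r$. Within a job the $b_Q$ have disjoint supports, and $\sum_\omega\omega\otimes\omega=2\,\mathrm{Id}$. Hence $\int_J(M_r-S_r)\,dt$ is a multiple of the identity at each point. We define
\[
Z_r(t)=\int_{\inf J}^t(S_r-M_r)\,dt',\qquad z_r=\cD Z_r,\qquad\vartheta_{r+1}=\vartheta_r+z_r .
\]
Then $Z_r=O_\lambda(\gamma^rI)$, and $z_r$ vanishes at both ends of $J$. We extend it by zero. By Lemma \ref{lm:weight} and $\sum\varepsilon_i\le K^{1/2}$,
\begin{equation}\label{eq:z}
\begin{gathered}
z_r,\ u[z_r]=O_\lambda(\gamma^r\lambda^2\sup I),\\
\|\nabla^jz_r\|_{L^2}\lesssim\lambda^jK^{1/2}X^{-1},\qquad a\|z_r\|_{L^1}\lesssim K^{1/2}X^{-2}.
\end{gathered}
\end{equation}
Together with Bernstein's inequality for $\theta$, this shows that all the $\vartheta_r$ and $z_r$ satisfy the hypotheses made on $\theta$ in Lemma \ref{lm:weight}.

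We now define the wave of the job. Let $v=u[\vartheta_1]$; this same velocity is used in all rounds of the task. If the slot starts at $t_*$, put
\[
w=\re(ge^{i\xi\cdot x}),\qquad g=e^{i\Phi}b,\qquad\Phi=-\int_{t_*}^t\xi\cdot v\,dt' .
\]
There is no circularity, since $z_0$ does not involve the phases. Lemma \ref{lm:wave} applies with
\[
\sigma=kaL\lambda=\begin{cases}B^{40}\lambda&\text{for type 1},\\ B^{340}\lambda&\text{for type 2}.\end{cases}
\]
Let $F_r$ be the sum, over the jobs of round $r$, of the matrices $F$ in part (c) of that lemma. By \eqref{eq:ident}, $\sigma G^2/k^2=a\lambda\cdot a\lambda_*^{-2}$. The slots are disjoint, so $F_r=O_\lambda(a\lambda\gamma^rI)$. Set
\[
S_{r+1}=-F_r-2\cT(\vartheta_r,z_r)-\cT(z_r,z_r)-\nu\Lambda^{2\alpha}Z_r .
\]
By \eqref{eq:stress},
\[
\cE(\vartheta_{r+1})+\cD(M_r+F_r+S_{r+1})=\cE(\vartheta_r)+\cD S_r .
\]
By Lemma \ref{lm:weight}, $S_{r+1}=O_\lambda(a\lambda\gamma^rI)=O_\lambda(\gamma^{r+1}I/|J|)$. So the next round can begin.

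Let $\bar\theta$ be $\theta$ plus all correctors of all tasks, and $\bar u=u[\bar\theta]$. Then $\bar\theta,\bar u=O_\lambda(a)$ and
\begin{equation}\label{eq:bar}
\cE(\bar\theta)+\cD\Big(\sum(M_r+F_r)+\bar S\Big)=0,\qquad|\bar S|\lesssim X^{-20N}Ka^2\lambda^{-1},
\end{equation}
where $\bar S$ is the sum of the final stresses $S_{r_0}$, of which at most two are present at any time. On the working interval of a task, $\bar\theta-\vartheta_1$ consists only of the correctors of that task with $r\ge1$. By \eqref{eq:task} and \eqref{eq:z},
\begin{equation}\label{eq:mismatch}
\bar u-v=O_\lambda(v_*),\qquad v_*=\begin{cases}aB^{41}/K&\text{for type 1},\\ aK^{-3/2}&\text{for type 2}.\end{cases}
\end{equation}

\subsubsection{The new temperature}
We truncate each $z_r$ smoothly to frequencies $|\zeta|\le B\lambda$, and each $g$ to $|\zeta|\le|\xi|/2$. The changes are negligible, and so are their space derivatives and first time derivatives. We keep the same notation and define
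\[
\theta_+=\bar\theta+w,
\]
where $w$ is the wave of the current slot, and $w=0$ in empty slots.

The function $\theta_+$ is Lipschitz in time, has zero mean, and equals $\theta$ at $t=0$ and $t=T$. In each slot its spectrum lies in $\{|\zeta|\le\mu\}$, and the spectra of $\bar\theta$ and $w$ are disjoint. By Lemma \ref{lm:wave}(a) and \eqref{eq:ident},
\begin{equation}\label{eq:size}
|\theta_+|+|u[\theta_+]|\lesssim a_+/B,\qquad\|w\|_{L^2}^2\lesssim X^{-2}K^2B^{-40}.
\end{equation}
With \eqref{eq:z}, this gives $\|\theta_+-\theta\|_{L^2}^2\lesssim EB^{-13}$.

\subsubsection{The new stress}
In the slot of a job, the mean stress in Lemma \ref{lm:wave}(c) cancels the sum in \eqref{eq:bar}. Up to negligible terms, we are left with
\begin{align*}
\cE(\theta_+)+\cD\bar S={}&\re\Big(e^{i\Phi}\sum_Qh_Q'b_Q\,e^{i\xi\cdot x}\Big)\\
&+\re\Big(\big(i\xi\cdot(\bar u-v)g+\bar u\cdot\nabla g\big)e^{i\xi\cdot x}\Big)\\
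&+u[w]\cdot\nabla\bar\theta+\nu\Lambda^{2\alpha}w+\re(fe^{2i\xi\cdot x}).
\end{align*}
In an empty slot the right hand side is absent.

\smallskip
\emph{Switching term.} The first line vanishes outside the new windows, and in a new window $J'$ it involves at most one square $Q$. By Lemma \ref{lm:wave}(b) and \eqref{eq:ident}, it equals $-\cD R_{+,1}$ with
\[
|R_{+,1}|\lesssim\frac{G}{k^2|J'|}1_{\frac32Q}\lesssim\frac1B\,\frac{a_+}{\mu^2|J'|}W_+(x-x_Q).
\]
This gives (A2) for $X_+$, using only one of the three points allowed.

\smallskip
\emph{Oscillating terms.} By Lemma \ref{lm:wave} and \eqref{eq:mismatch}, the other two lines equal $\cD$ of a stress supported in the squares $\frac32Q$ of the job, of size
\[
\lesssim\frac{v_*G}{k}+\frac{a\sigma G}{k^2}+\frac Gk+\frac{\sigma^2G^2}{k^3}.
\]
Here we used $k^{2\alpha}\le k$. We have $\lambda\le\lambda_*$ for type 1, and $\lambda\lesssim K^{-3/4}\lambda_*$ for type 2 by \eqref{eq:task} and \eqref{eq:lstar}. After division by $a_+^2/\mu$, the four terms are therefore bounded by
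\begin{align*}
&B^{59}K^{-2}+B^{58}K^{-2}+a^{-1}+B^{78}K^{-2}&&\text{for type 1},\\
&B^{-82}K^{-5/2}+B^{308}K^{-11/4}+a^{-1}+B^{478}K^{-7/2}&&\text{for type 2}.
\end{align*}
Recall that $K=B^{2000}$. The stress is thus at most $a_+^2\mu^{-1}\sum_Q\varepsilon W_+(x-x_Q)$, where
\[
\varepsilon=B^{80}K^{-2}\ \text{ for type 1},\qquad\varepsilon=K^{-5/2}\ \text{ for type 2}.
\]
The corresponding values of $n_j\varepsilon^{1/2}$ are $KB^4$ and $KB^{-136}$.

\smallskip
\emph{Remainders.} The sum of all negligible terms has zero mean, so it is $\cD$ of a negligible stress. By \eqref{eq:mu},
\[
a_+^2\mu^{-1}K^{-3}W_+\ge X^{-18N}a^2\lambda^{-1}\quad\text{everywhere}.
\]
By \eqref{eq:bar}, one more term $K^{-3}W_+$ in the envelope takes care of both this stress and $\bar S$.

\smallskip
Let $R_{+,2}$ be the stress produced by the oscillating terms and the remainders, and let $V_+$ be the envelope just found. Since $\sum_QW_+(x-x_Q)$ is bounded, we have
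\begin{equation}\label{eq:room}
V_+\lesssim B^{80}K^{-2},\qquad\sum_i\varepsilon_{+,i}^{1/2}\le2KB^4,\qquad\varepsilon_{+,i}\ge K^{-3}.
\end{equation}
This implies (A3) for $X_+$ and completes the proof. \qed

\subsection{Proof of Theorem \ref{th:connect}}\label{sub:limit}
We use three facts, which will be needed again in the next section.

\emph{Scaling.} If $\theta$ solves \eqref{eq:qg} on $[0,AT]$ with viscosity $\nu/A$, then $A\theta(x,At)$ solves it on $[0,T]$ with viscosity $\nu$.

\emph{Starting the iteration.} Fix a large $X=X_0$. Let $\theta_0$ be Lipschitz on a time interval of length at least $1$, with spectrum in $\{0<|\zeta|\le X^N\}$ and $|\theta_0|+|u[\theta_0]|\le a$. If $\cE(\theta_0)$ is small enough in $L^\infty_tL^2_x$, then $(\theta_0,-\cD^{-1}\cE(\theta_0))$ is $X$-admissible. Indeed, we can take $\lambda=X^N$, $R_1=0$ and $V=K^{-3}W$ on every block.

\emph{Passing to the limit.} Let $X_{q+1}=X_q^{1+\delta}$. Suppose that $(\theta_q,R_q)$ is $X_q$-admissible and that $\|\theta_{q+1}-\theta_q\|_{L^2}\le2E_q^{1/2}$. We have $E_q^{1/2}\le X_q^{-0.99}$, and the frequencies of this difference are at most $X_q^{3\cdot10^{10}}$. Hence
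\begin{equation}\label{eq:Hs}
\sup_t\|\Lambda^s(\theta_{q+1}-\theta_q)\|_{L^2}\le X_q^{-1/2}.
\end{equation}
If $\|\theta_0\|_{L^2}\le1$ and $X_0$ is large, the hypothesis $\|\theta_q\|_{L^2}\le2$ thus persists, and $\theta_q$ converges in $C_tH^s$. By \eqref{eq:RL1}, $R_q\to0$ in $L^1$. So the limit is a weak solution.

Now let $\Theta(t)=(1-t/T)\theta^0+(t/T)\theta^1$, and choose $X_0$ so large that $X_0^N$ exceeds all frequencies of $\Theta$. Put $\theta_0(t)=A^{-1}\Theta(t/A)$ on $[0,AT]$. With viscosity $\nu/A$ we have $\cE(\theta_0)=O(A^{-2})$, so the iteration can be started when $A$ is large. We apply Proposition \ref{pr:step} repeatedly, pass to the limit and rescale. The solution obtained joins $\theta^0$ to $\theta^1$.

For the last assertion, we join $0$ to $\cos x_1$, then $\cos x_1$ to $0$, and extend periodically. The resulting function is continuous with values in $H^s$, so it is a weak solution across the junctions. It is in the energy class when $\alpha\le s$. \qed

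\section{Weak solutions with prescribed $L^2$ norm}\label{sec:energy}

\subsection{Control of the energy}
The perturbation in Proposition \ref{pr:step} has much less energy than $E$. We now use the room left in (A2) and \eqref{eq:room} to add a second perturbation, whose energy is of order $E$ and can be adjusted.

\begin{Proposition}\label{pr:energy}
Let $X$ and $(\theta,R)$ be as in Proposition \ref{pr:step}, and let $y\in\T^2$. Let $e$ be a $1$-Lipschitz function such that
\begin{equation}\label{eq:gap}
\big|e(t)-\|\theta(t)\|_{L^2}^2-E\big|\le E/2\quad\text{for all }t.
\end{equation}
Then there is an $X_+$-admissible pair $(\theta_+,R_+)$ which satisfies \eqref{eq:gap} with $E_+$ in place of $E$, and $\sup_t\|\theta_+-\theta\|_{L^2}\le2E^{1/2}$. Moreover, there is a function $c$ such that at every time
\begin{equation}\label{eq:test}
\int\theta_+c\,dx\ge\frac E4,\quad\|c\|_{L^2}\le2E^{1/2},\quad\|c\|_{L^{3/2}}+\|c\|_{L^2(|x-y|>2/X)}\le\frac EX .
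\end{equation}
\end{Proposition}

\begin{proof}
We keep the slots and the functions $\bar\theta$, $w$ of the previous proof, and we take $\theta_+=\bar\theta+w+c$.

\smallskip
\emph{The energy gap varies slowly.} Let $\Delta(t)=e(t)-\|\theta(t)\|_{L^2}^2-E_+$. By \eqref{eq:param} and \eqref{eq:gap}, $0.4E\le\Delta\le1.5E$. We multiply \eqref{eq:relaxed} by $\theta$ and use Bernstein's inequality and \eqref{eq:RL1}. On a block of frequency $\lambda$ this gives
\[
|\Delta'|\lesssim\lambda+a\lambda^2\|R\|_{L^1}\lesssim a\lambda KX^{-2}.
\]
By (A1),
\begin{equation}\label{eq:osc}
\text{the oscillation of $\Delta$ over two adjacent slots is }\lesssim KX^{-2}.
\end{equation}

\smallskip
\emph{The clouds.} Fix a real, radial Schwartz function $\varphi$ on $\R^2$, with $\|\varphi\|_{L^2}=1$ and $\hat\varphi$ supported in $\{\frac18\le|\zeta|\le\frac14\}$. Its velocity is also a Schwartz function, and $u[\varphi]\cdot\nabla\varphi=0$ by symmetry.

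Number the slots consecutively, and let slot $l$ start at $t_l$ and have frequency $\mu$. Let $n_0=\lfloor K^2B^{-21}\rfloor$. For each $l$ in turn, choose $n_0$ squares in the disc $\{|x-y|<1/X\}$. We require them to be at distance at least $10d_+$ from each other, from the squares chosen for $l-1$, and from the squares of the jobs in slots $l$ and $l+1$. This is possible because at most $K^3$ squares are excluded, while the disc contains $\approx(Xd_+)^{-2}\ge X$ squares.

At time $t_l$, place in each chosen square a grid of $m\approx(\mu d_+/B)^2$ points $Y$ with spacing $B/\mu$. During slots $l$ and $l+1$ let them move according to $Y'=\bar u(Y,t)$. These two slots last $\lesssim1/(Ba\lambda)$, and $\bar u=O_\lambda(a)$. So each point moves by much less than $d_+$, and mutual distances remain at least $B/(2\mu)$.

Let $\varphi_Y$ be the periodization of $\varphi(\mu(x-Y(t)))$. Define
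\[
c=\sum_lc_l,\qquad c_l=\kappa_l\sum_{i=1}^{n_0}h_{l,i}(t)\sum_{Y\text{ from square }i}\varphi_Y,\qquad\kappa_l^2\,n_0m\mu^{-2}=\Delta(t_l).
\]
Here $h_{l,i}$ rises linearly from $0$ to $1$ in the $i$-th new window of slot $l$, and returns linearly to $0$ in the $i$-th new window of slot $l+1$. There are enough windows by \eqref{eq:count}. The first cloud is fully present from the start, and the last one is not removed. The amplitude is
\[
\kappa_l\approx\Big(\frac{EB^2}{n_0d_+^2}\Big)^{1/2}\approx\frac{a_+}B .
\]
Hence $|c|+|u[c]|\lesssim a_+/B$. Adjacent slots have frequencies within a factor $2$. So the spectrum of $c$ satisfies (A1) for $X_+$, and it is disjoint from that of $\bar\theta$.

\smallskip
\emph{The stress.} Interactions between different vortices, including periodic images, are negligible by the rapid decay of $\varphi$ and $u[\varphi]$. So are the interactions between $c$ and $w$, by Lemma \ref{lm:wave}(a). Up to negligible terms, the addition of $c$ therefore changes $\cE$ by the sum of the functions $\kappa_l(h_{l,i}'\varphi_Y+h_{l,i}f_Y)$, where
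\[
f_Y=(\bar u-\bar u(Y))\cdot\nabla\varphi_Y+u[\varphi_Y]\cdot\nabla\bar\theta+\nu\Lambda^{2\alpha}\varphi_Y .
\]
We have $|f_Y|\lesssim(a\lambda+\mu)(1+\mu|x-Y|)^{-10}$. Since the frequencies of $\bar\theta$ are at most $2B\lambda$, both $f_Y$ and $\varphi_Y$ have spectrum in $\{\mu/16\le|\zeta|\le\mu/2\}$. On this annulus $\cD^{-1}$ gains a factor $\mu^{-2}$ and preserves the decay. Moreover, for the points coming from one square $Q$,
\[
\sum_Y(1+\mu|x-Y|)^{-10}\lesssim W_+(x-x_Q).
\]

In a new window $J'$, the terms with $h_{l,i}'$ involve at most two squares. Each gives a stress $\lesssim B^{-1}a_+\mu^{-2}|J'|^{-1}W_+(x-x_Q)$. We add these to $R_{+,1}$, and (A2) still holds.

The terms with $f_Y$ involve at most $2n_0$ squares at any time. As $\lambda\lesssim\mu/K$, each gives a stress
\[
\lesssim\frac{a_+(a\lambda+\mu)}{B\mu^2}W_+(x-x_Q)\lesssim\frac{B^{18}}{K^2}\,\frac{a_+^2}\mu W_+(x-x_Q).
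\]
We add these to $R_{+,2}$, with $\varepsilon=B^{20}K^{-2}$. Then $2n_0\varepsilon^{1/2}\le K$, so (A3) still holds by \eqref{eq:room}. Negligible terms are absorbed as before.

\smallskip
\emph{The energy.} The vortices are orthogonal up to negligible terms, and a fully present square of the cloud $c_l$ has energy $\Delta(t_l)/n_0$. In slot $l$, the squares of $c_{l-1}$ are replaced one by one by those of $c_l$. Thus $\|c(t)\|_{L^2}^2$ is a convex combination of $\Delta(t_{l-1})$ and $\Delta(t_l)$, up to an error $\lesssim E/n_0$. By \eqref{eq:osc},
\[
\big|\|c(t)\|_{L^2}^2-\Delta(t)\big|\lesssim KX^{-2}.
\]
By \eqref{eq:z}, the same bound holds for $\|\bar\theta\|_{L^2}^2-\|\theta\|_{L^2}^2$. The functions $\bar\theta$, $w$ and $c$ are orthogonal up to negligible terms. So \eqref{eq:size} and \eqref{eq:param} give
\[
\big|e-\|\theta_+\|_{L^2}^2-E_+\big|\lesssim X^{-2}K^2B^{-40}\le B^{-11}E_+ .
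\]
This proves \eqref{eq:gap} for $\theta_+$. The bound for $\theta_+-\theta$ and the first two bounds in \eqref{eq:test} follow as well. Finally, $c$ is negligible for $|x-y|>2/X$, and
\[
\|c\|_{L^{3/2}}\lesssim E^{2/3}(a_+/B)^{-1/3}\le EX^{-2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:profile}}
We may assume that $e\le1$. Choose $X_0$ so large that $E_0\le\frac12\min e$ and $\sum_qX_q^{-1/2}\le\min\{1,\eta(\min e)^{1/2}\}$. On $[0,AT]$, with viscosity $\nu/A$, take
\[
\theta_0(x,t)=\big(e(t/A)-E_0\big)^{1/2}\,\frac{\cos x_1}{\sqrt2\,\pi}.
\]
The nonlinear term vanishes on $\theta_0$, so $\cE(\theta_0)=O(1/A)$. For all large $A$ the iteration can be started as in Section \ref{sub:limit}. Moreover, $e(t/A)$ is then $1$-Lipschitz and satisfies \eqref{eq:gap}.

Let $(y_q)$ be a dense sequence in $\T^2$. We apply Proposition \ref{pr:energy} repeatedly, with $y=y_q$ at step $q$. The limit $\theta$ is a weak solution in $C_tH^s$ with $\|\theta(t)\|_{L^2}^2=e(t/A)$. By \eqref{eq:Hs},
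\[
\|\Lambda^s\theta(t)\|_{L^2}\le\|\theta_0(t)\|_{L^2}+\eta(\min e)^{1/2}\le(1+\eta)\|\theta(t)\|_{L^2}.
\]

Fix a time $t$ and a nonempty open set $U$. For infinitely many $q$, the set $U$ contains the disc with center $y_q$ and radius $2/X_q$. For such $q$, let $c$ be the function given by \eqref{eq:test} at step $q$. Since
\[
\|\theta-\theta_{q+1}\|_{L^2}\le4E_{q+1}^{1/2}\le4(E_q/B_q)^{1/2},
\]
we obtain
\[
\frac{E_q}8\le\int\theta(t)c(t)\,dx\le\big(\|\theta(t)\|_{L^3(U)}+1\big)\frac{E_q}{X_q}.
\]
Letting $q\to\infty$ shows that $\theta(t)\notin L^3(U)$. The function $A\theta(x,At)$ is the required solution. \qed

\subsection{Proof of Theorem \ref{th:leray}}
By compactness there is $\eta>0$ such that $e'<-2(1+\eta)^2e$ on $[0,T]$. Let $\theta$ be the solution given by Theorem \ref{th:profile}, with $\nu=1$. Since $\alpha\le s$ and $\theta$ has zero mean, for $0\le t_1<t_2\le T$ we have
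\[
2\int_{t_1}^{t_2}\|\Lambda^\alpha\theta\|_{L^2}^2\,dt\le2(1+\eta)^2A^2\int_{t_1}^{t_2}e\,dt<\|\theta(t_1)\|_{L^2}^2-\|\theta(t_2)\|_{L^2}^2 .
\]
This proves (2), while (1) and (3) are part of Theorem \ref{th:profile}. For $t\ge T$ we continue $\theta$ by Resnick's Leray--Hopf solution with datum $\theta(T)$. Adding the two energy inequalities gives \eqref{eq:energy} for $t_1\le T<t_2$. Hence $\theta$ is a global Leray--Hopf solution. \qed

\end{document}
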